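\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{question}{Open problem}[section]

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sb}{\mathcal{S}}
\newcommand{\conv}{\mathrm{conv\;}}

\numberwithin{equation}{section}

\begin{document}

\title{Sierksma's conjecture, asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Tverberg's theorem, Sierksma's conjecture, polynomial method}
\subjclass[2020]{Primary 52A35, secondary 52A37, 55M20}

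\begin{abstract} Sierksma conjectured in 1979 that every set of $(r-1)(d+1)+1$ points in $\R^d$ has at least $((r-1)!)^d$ Tverberg partitions. We prove that there are at least $((r-1)!/\sqrt r)^d$ of them when $r$ is a prime power, and at least $((r-1)!\,e^{-o(r)})^d$ for arbitrary $r$. The first bound also holds for continuous maps, and both hold for the plus minus partitions of B\'ar\'any and Sober\'on. The proof combines a Borsuk--Ulam type argument with Hermite interpolation.
\end{abstract}

\maketitle

\section{Introduction and main result}\label{introd}

Let $d\ge 1$ and $r\ge 2$ be integers, put $n=(r-1)(d+1)+1$, and let $A=\{a_1,\ldots,a_n\}\subset \R^d$. A {\sl Tverberg partition} of $A$ is an unordered partition into $r$ sets whose convex hulls have a common point. We write $T(A)$ for the number of Tverberg partitions, and $[n]$ for $\{1,\ldots,n\}$. The starting point is the following result \cite{tv}; see \cite{survey} for its history.

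\begin{theorem}[Tverberg's theorem]\label{th:tverb} Every such set $A$ has $T(A)\ge 1$.
\end{theorem}

B\'ar\'any and Sober\'on \cite{pm} showed that one can also ask for a partition in which the common point is an affine combination of each part with a few prescribed negative coefficients. Both theorems produce one partition. How many must there be? Sierksma \cite{sier} conjectured that
\[
T(A)\ge ((r-1)!)^d,
\]
which would be best possible. This is known when $d=1$ or $r=2$, and for seven points in the plane \cite{hell3,sob7}. When $r$ is prime, Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{vz} proved
\begin{equation}\label{vz}
T(A)\ge \frac 1{(r-1)!}\left(\frac r2\right)^{(r-1)(d+1)/2},
\end{equation}
and Hell \cite{hell1} obtained a similar bound for prime powers. For large $r$ these bounds are below the square root of the conjectured value. For arbitrary $r>d$ Hell \cite{hell2} proved $T(A)\ge (r-d)!$. See also the recent preprint \cite{bb} on the case when $r$ is not a prime power. Our main result comes much closer to the conjecture.

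\begin{theorem}\label{th:main} Let $q\le r$ be a prime power. Then every set $A$ of $n$ points in $\R^d$ satisfies
\[
T(A)\ge \binom rq^{-1}\left(\frac{(q-1)!}{\sqrt q}\right)^d.
\]
\end{theorem}

So if $r$ itself is a prime power, the conjecture holds up to the factor $r^{d/2}$, which is polynomial in $r$. In general the bound is at least $((r-1)!)^d\,r^{-d/2-(d+1)(r-q)}$. For large $r$ there is a prime $q\le r$ with $r-q\le r^{0.525}$, by \cite{bhp}. This gives the following.

\begin{corollary}\label{cor:all} There is an absolute constant $C$ such that, for all $r$ and $d$,
\[
T(A)\ge ((r-1)!)^d\exp\left(-Cd\,r^{0.525}\log r\right).
\]
\end{corollary}

Thus the least possible value of $T(A)$ agrees with Sierksma's number up to a factor $e^{o(n)}$ as $r\to\infty$, uniformly in $d$. We do not prove the exact conjecture.

For prime powers we obtain a count in the topological Tverberg theorem \cite{bss,oz,vol} as well.

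\begin{theorem}\label{th:top} Let $r$ be a prime power and let $f$ be a continuous map from the simplex with vertex set $[n]$ to $\R^d$. The number of partitions of $[n]$ into $r$ faces whose images have a common point is at least
\[
\frac{r^n}{r!}\cdot\frac{n!}{n^n}\ge \left(\frac{(r-1)!}{\sqrt r}\right)^d.
\]
\end{theorem}

For instance, when $r=5$ and $d=2$ this gives $210$ partitions, while (\ref{vz}) gives $11$ and the conjecture predicts $576$. The theorem fails for other $r$ in high dimensions \cite{frick,mw}, so convexity has to be used in Theorem~\ref{th:main}.

In the next two statements $n\ge 2$ is arbitrary. For a finite set $\Omega$, the {\sl join} $\Omega^{*n}$ is the simplicial complex with vertex set $[n]\times\Omega$ whose faces are the maps $\al:J\to\Omega$, $J\subset[n]$. We call $J$ the {\sl domain} of $\al$ and put $|\al|=|J|$. The facets are the $|\Omega|^n$ faces with domain $[n]$. A group acting on $\Omega$ acts on $\Omega^{*n}$, and the action of a group $G$ on $G^{*n}$ is free. Theorem~\ref{th:top} comes from a counting version of the Borsuk--Ulam theorem.

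\begin{theorem}\label{th:bu} Let $p$ be a prime, $G=(\Z_p)^k$, and let $V$ be a real representation of $G$ of dimension $n-1$ with no nonzero fixed vector. Every continuous equivariant map $\Psi:G^{*n}\to V$ has a zero on at least $|G|^n\,n!/n^n$ closed facets.
\end{theorem}

All these results rest on one proposition, which says that a sparse family of faces can be avoided at the level of chains. Our chain complexes are augmented, with the empty face in degree $-1$, and our chain maps are the identity in that degree.

\begin{prop}\label{avoid} Let $G$ be a group of order $q$ and let $\F$ be an infinite field. Let $\Sb$ be a $G$-invariant family of nonempty faces of $G^{*n}$ with
\begin{equation}\label{sparse}
\sum_{\chi\in\Sb}\frac{|\chi|^{|\chi|}}{|\chi|!\,q^{|\chi|}}<1.
\end{equation}
Then there is an equivariant chain map $\phi:C(G^{*n};\F)\to C(G^{*n};\F)$ such that, for every face $\al$, the chain $\phi(\al)$ is a combination of faces that have the same domain as $\al$ and contain no member of $\Sb$.
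\end{prop}

Several ideas in the proofs have earlier sources. Counting partitions by finding an equivariant cycle that avoids a small set of facets is the method of \cite{vz}, where the cycle is a random sphere. Contracting a slowly moving family of cocycles is Gromov's idea \cite{gro}; see also \cite{kar}. Our contraction is built from polynomials that vanish to high order, as in the method of multiplicities \cite{dkss}. The choice of these orders, and the use of products of powers, are modelled on multiplier ideals \cite{laz}, but no algebraic geometry is needed. When $q<r$, convexity enters in the spirit of topological proofs of colourful theorems such as \cite{km}.

Section~\ref{constants} discusses the constants. In Section~\ref{proofs} we derive the three theorems from Proposition~\ref{avoid} and a fact about Euler classes. Section~\ref{variants} treats plus minus and colourful partitions. The fact about Euler classes is proved in Section~\ref{euler}, and Proposition~\ref{avoid} in Section~\ref{poly}.

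\section{The constants}\label{constants}

{\bf Example 1.} This is Sierksma's configuration. Take $r-1$ copies of each vertex of a $d$-simplex, together with its centre. A common point of the $r$ parts cannot lie on the boundary of the simplex, because all $r$ parts would then need a copy of the same vertex. Hence each of the $r-1$ parts that miss the centre contains one copy of every vertex, and there are exactly $((r-1)!)^d$ Tverberg partitions. The count does not change when the copies are moved slightly apart. So Theorem~\ref{th:top} is within a factor $r^{d/2}$ of the truth.

\bigskip
For a finite set $\Omega$ let $W_\Omega\subset\R^\Omega$ be the subspace of vectors with coordinate sum zero. Let $v_j$, $j\in\Omega$, be the orthogonal projection of the $j$th unit vector to $W_\Omega$. Up to scaling, the only linear dependence among these vectors is $\sum_j v_j=0$.

\bigskip
{\bf Example 2.} The constant in Theorem~\ref{th:bu} cannot be improved in general. Take $n=|G|$ and $V=W_G$, and let $\Psi$ be affine on faces with $\Psi(x,g)=v_g$. A facet contains a zero exactly when it is a bijection $[n]\to G$. There are $n!=|G|^n\,n!/n^n$ such facets.

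\bigskip
We also record the inequality stated in Theorem~\ref{th:top}: for $q\ge 2$ and $m=(q-1)(d+1)+1$,
\begin{equation}\label{stirling}
\frac{q^m}{q!}\cdot\frac{m!}{m^m}\ge \left(\frac{(q-1)!}{\sqrt q}\right)^d.
\end{equation}
Indeed, $m=q+(q-1)d\ge 3q/2$. Stirling's formula gives $m!/m^m\ge\sqrt{2\pi m}\,e^{-m}$ and $q!\le\sqrt{2\pi q}\,(q/e)^qe^{1/24}$. So the left hand side is at least
\[
\sqrt{m/q}\;e^{-1/24}\,(q/e)^{(q-1)d}\ge (q/e)^{(q-1)d}.
\]
Finally, $(q/e)^{q-1}\ge (q-1)!\,e^{23/24}/\sqrt{2\pi q}\ge (q-1)!/\sqrt q$.

\section{Proof of the theorems}\label{proofs}

We use simplicial chains for simplicial complexes and singular chains for subsets of a vector space. The vertices of each simplex are ordered in a $G$-invariant way: by the index $x\in[n]$ in a join, and in the usual way in a barycentric subdivision. Simplicial chains can therefore be regarded as singular ones.

We need the equivariant {\sl acyclic carrier lemma}. Let $G$ act freely on a simplicial complex $Z$, and let $\D$ be a chain complex with a $G$-action. Suppose that to each simplex $\sigma$ of $Z$ we assign a subcomplex $\D(\sigma)\supset\D_{-1}=\F$, with $\D(g\sigma)=g\D(\sigma)$ and with $\D(\tau)\subset\D(\sigma)$ whenever $\tau\subset\sigma$. If $H_{\dim\sigma-1}(\D(\sigma))=0$ for all $\sigma$, then there is an equivariant chain map $C(Z)\to\D$ that sends each $\sigma$ into $\D(\sigma)$. If all $\D(\sigma)$ are acyclic, then any two such maps are joined by an equivariant chain homotopy that sends each $\sigma$ into $\D(\sigma)$. Both statements follow by induction on dimension, treating one simplex in each orbit.

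In the rest of this section $G=(\Z_p)^k$ and $\F$ is an infinite field of characteristic $p$. Let $V=V_0\oplus V_1$ be an orthogonal representation of $G$, where $V_0$ is the subspace of fixed vectors and $V_1=V_0^{\perp}$. Let $B$ be the unit ball of $V_0$, and set
\[
E_1=G^{*(\dim V_1+1)},\qquad Z=B\times E_1,\qquad \partial Z=\partial B\times E_1.
\]
Then $\dim Z=\dim V$ and $G$ acts freely on $Z$. Triangulate $Z$ invariantly, with $\partial Z$ a subcomplex. For a simplex $\sigma\subset\partial Z$ let $\bar\sigma\subset\partial B$ be its projection. We assume that each $\bar\sigma$ has diameter at most one, and define
\[
O_\sigma=\{\xi\in V:\ \langle w,\xi\rangle<|\xi|/2\ \mbox{ for some } w\in\bar\sigma\}\subset V\setminus\{0\}.
\]
If $V_0=0$, then $Z=E_1$ and $\partial Z$ is empty.

\begin{prop}\label{degree} There is no equivariant chain map $\theta:C(Z;\F)\to C(V\setminus\{0\};\F)$ such that $\theta(\sigma)$ is supported in $O_\sigma$ for every simplex $\sigma\subset\partial Z$.
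\end{prop}

{\bf Proof} of Theorem~\ref{th:bu}. Let $\Sb$ be the family of facets on which $\Psi$ has a zero, and suppose that $|\Sb|<|G|^n\,n!/n^n$. Then (\ref{sparse}) holds. Let $\K$ be the complex $G^{*n}$ with the facets in $\S b$\footnote{Here and below only the open top-dimensional cells are removed.} removed.

The map $\Psi$ has no zero on the subcomplex formed by the remaining facets and their faces. The other faces of $\K$ have dimension at most $n-2$, the action is free, and $V\setminus\{0\}$ is $(n-3)$-connected. So this restriction of $\Psi$ extends to an equivariant map $\Psi':\K\to V\setminus\{0\}$. Proposition~\ref{avoid} gives an equivariant chain map $\phi:C(G^{*n})\to C(\K)$. The composition $\Psi'_\#\phi$ contradicts Proposition~\ref{degree} with $V_0=0$.\qed

\bigskip
{\bf Proof} of Theorem~\ref{th:top}. Let $G=(\Z_p)^k$ have order $r$, and let $V=W_G\otimes\R^{d+1}$. This representation has dimension $n-1$ and no nonzero fixed vector. Consider a point $z=\sum_x\lambda_x\,(x,g_x)$ of $G^{*n}$. For $g\in G$ put $\omega_g=\sum_{x:\,g_x=g}\lambda_x$. If $\omega_g>0$, let $z_g$ be the point of the simplex with barycentric coordinates $\lambda_x/\omega_g$ at the vertices $x$ with $g_x=g$, and zero at the others. Define
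\[
\Psi(z)=\sum_{g:\,\omega_g>0}\omega_g\,v_g\otimes(f(z_g),1).
\]
This map is continuous and equivariant. It vanishes if and only if all $\omega_g$ equal $1/r$ and all $f(z_g)$ coincide. So a facet $\chi:[n]\to G$ contains a zero if and only if the sets $\chi^{-1}(g)$ form a partition of the required kind. Each partition corresponds to $r!$ facets. Now apply Theorem~\ref{th:bu} and (\ref{stirling}).\qed

\bigskip
{\bf Proof} of Theorem~\ref{th:main}. For $q=2$ the bound is less than one, so we assume $q\ge 3$. A small perturbation of $A$ creates no new Tverberg partition, so we may also assume that the coordinates of the points are algebraically independent. We will use the following consequence (see \cite{tv} or \cite[Proposition 1.1]{pm}).

\begin{itemize}
\item[($*$)] If $\ell\ge 2$ disjoint subsets of $A$ have affine hulls with a common point, then together they have at least $(\ell-1)(d+1)+1$ points.
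\end{itemize}

Let $G=(\Z_p)^k$ have order $q$. Let $\Omega$ be the union of $G$ and $s=r-q$ further elements, on which $G$ acts trivially. Following Sarkaria \cite{sark}, in the form given in \cite{onn}, put
\[
V=W_\Omega\otimes\R^{d+1},\qquad u_{x,j}=v_j\otimes(a_x,1),
\]
and let $\Psi:\Omega^{*n}\to V$ be affine on faces with $\Psi(x,j)=u_{x,j}$. As in the previous proof, a face contains a zero of $\Psi$ if and only if its $r$ colour classes have intersecting convex hulls. By ($*$) such a face is a facet. We call it a {\sl Tverberg facet}. Note that $\dim V=n-1$.

Let $\Sb$ consist of the restrictions of the Tverberg facets $\chi$ to $\chi^{-1}(G)$. This is an invariant family of faces of $G^{*n}$, and $|\Sb|\le T(A)\,r!/s!$. By ($*$) every member has size at least $m=(q-1)(d+1)+1$. Since $q>e$, the quantity $j^j/(j!\,q^j)$ decreases with $j$. So if (\ref{sparse}) fails, then
\[
T(A)\ge\frac{s!}{r!}\,|\Sb|\ge\frac{s!}{r!}\cdot\frac{q^m\,m!}{m^m}=\binom rq^{-1}\frac{q^m}{q!}\cdot\frac{m!}{m^m},
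\]
and (\ref{stirling}) finishes the proof. We assume that (\ref{sparse}) holds and derive a contradiction.

Let $\K$ be $\Omega^{*n}$ with the Tverberg facets removed, and take $\phi$ from Proposition~\ref{avoid}. Every face of $\Omega^{*n}$ is a join $\al*\al'$, where $\al$ takes values in $G$ and $\al'$ in $\Omega\setminus G$. Define
\[
\hat\phi(\al*\al')=\phi(\al)*\al'.
\]
This makes sense because $\phi$ preserves domains, and the Leibniz rule for joins shows that $\hat\phi$ is a chain map. It is equivariant, and by the choice of $\Sb$ it takes values in $C(\K)$.

On $\K$ we have $|\Psi|\ge\delta$ for some $\delta>0$. Choose $\eps\in(0,1)$ with $\eps\,|u_{x,j}|<\delta/2$ for all $x$ and $j$. Form $Z$ for the representation $V$, and triangulate it so finely that each $\bar\sigma$ has diameter at most $\eps$. For $\sigma\subset\partial Z$, let $\K_\sigma$ be the subcomplex of $\Omega^{*n}$ induced by the vertices $(x,j)$ such that
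\[
\langle w,u_{x,j}\rangle\le 0\quad\mbox{ for some } w\in\bar\sigma.
\]
For the other simplices of $Z$ put $\K_\sigma=\Omega^{*n}$. We need two properties of these complexes.

First, $\sum_j u_{x,j}=0$ for every $x$. Hence $\K_\sigma$ is a join of $n$ nonempty sets, and it has no homology in degrees up to $n-2$. Second, the vectors $w$ are fixed by $G$. Hence, for each $x$, the complex $\K_\sigma$ contains all or none of the vertices $(x,g)$, $g\in G$. It is therefore invariant, and $\hat\phi$ maps $C(\K_\sigma)$ into $C(\K_\sigma\cap\K)$.

Since $\dim Z=n-1$, the carrier lemma gives an equivariant chain map $\psi:C(Z)\to C(\Omega^{*n})$ with $\psi(\sigma)\in C(\K_\sigma)$. Put
\[
\theta=\Psi_\#\,\hat\phi\,\psi:\ C(Z)\to C(V\setminus\{0\}).
\]
If $\sigma\subset\partial Z$, $w\in\bar\sigma$ and $\xi\in\Psi(\K_\sigma\cap\K)$, then
\[
\langle w,\xi\rangle\le\eps\max_{x,j}|u_{x,j}|<\delta/2\le|\xi|/2.
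\]
So $\theta(\sigma)$ is supported in $O_\sigma$, which contradicts Proposition~\ref{degree}.\qed

\section{Plus minus and colourful partitions}\label{variants}

We return to the setting of \cite{pm}, where at least one partition of the following kind was shown to exist.

\begin{corollary}\label{cor:pm} Let $A\subset\R^d$ consist of $(r-1)(d+1)+1$ points with algebraically independent coordinates. Let $M\subset A$ satisfy $|M|\le r-1$ and $\conv M\cap\conv(A\setminus M)=\emptyset$, and let $q\le r$ be a prime power. Then there are at least $\binom rq^{-1}((q-1)!/\sqrt q)^d$ partitions $\{A_1,\ldots,A_r\}$ of $A$ with the following property. For some $z\in\R^d$ and some nonzero numbers $\al(a)$, $a\in A$, we have
\[
\sum_{a\in A_j}\al(a)\,(a,1)=(z,1)\quad\mbox{ for all } j\in[r],
\]
and $\al(a)<0$ exactly when $a\in M$.
\end{corollary}

{\bf Proof.} We use the projective transformation of Blagojevi\'c and Ziegler \cite{bz}. Choose a linear functional $\ell$ on $\R^{d+1}$ with $\ell(a,1)<0$ on $M$ and $\ell(a,1)>0$ on $A\setminus M$. The points $a'=(a,1)/\ell(a,1)$ lie in the $d$-dimensional affine space $\{\ell=1\}$, so Theorem~\ref{th:main} applies to them.

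Take one of their Tverberg partitions, with common point $\zeta=\sum_{a\in A_j}\be(a)a'$, where the $\be(a)$ are convex coefficients. Some part misses $M$, so the last coordinate $\ga$ of $\zeta$ is positive. Put $(z,1)=\zeta/\ga$ and $\al(a)=\be(a)/(\ga\,\ell(a,1))$. By ($*$) no $\al(a)$ is zero, so the signs are as required.\qed

\bigskip
Now let $F_1,\ldots,F_m\subset\R^d$ be colour classes with $r$ points each. A colourful partition is given by bijections $\pi_x:F_x\to[r]$, $x\in[m]$. It has {\sl equal coefficients} if there are convex coefficients $\lambda_1,\ldots,\lambda_m$ such that $\sum_x\lambda_x\pi_x^{-1}(j)$ does not depend on $j$. Sober\'on \cite{sob} proved that such a partition exists when $m=(r-1)d+1$, and the colourful plus minus theorem of \cite{pm} is derived from this fact.

\begin{corollary}\label{cor:col} If $r$ is a prime power and $m=(r-1)d+1$, then a uniformly random colourful partition has equal coefficients with probability at least $m!/m^m$.
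\end{corollary}

{\bf Proof.} Identify $[r]$ with $G=(\Z_p)^k$ and fix bijections $\pi_x$. Let $\Psi:G^{*m}\to W_G\otimes\R^d$ be affine on faces, with
\[
\Psi(x,g)=\sum_{a\in F_x}v_{g\pi_x(a)}\otimes a.
\]
The facet $(g_x)_{x\in[m]}$ contains a zero exactly when the partition $(g_x\pi_x)_{x\in[m]}$ has equal coefficients. By Theorem~\ref{th:bu} this holds for at least an $m!/m^m$ fraction of the facets. Now average over the $\pi_x$.\qed

\bigskip
Theorem~\ref{th:bu} is sharp for $n=|G|$, but we have no matching example for larger $n$. Its constant is the only source of the factor $r^{d/2}$ in Theorem~\ref{th:top}.

\begin{question} If $V=W_G\otimes\R^{d+1}$ and $|G|=r$, can the bound in Theorem~\ref{th:bu} be raised to $r!\,((r-1)!)^d$?
\end{question}

A positive answer would prove Sierksma's conjecture for prime powers.

\section{Proof of Proposition~\ref{degree}}\label{euler}

Let $\sigma\subset\partial Z$. The complement of $O_\sigma$ in $V$ is
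\[
N_\sigma=\{\xi:\ \langle w,\xi\rangle\ge|\xi|/2\ \mbox{ for all } w\in\bar\sigma\}.
\]
This is a convex cone that contains no line. It contains $\bar\sigma$, because $\bar\sigma$ has diameter at most one. Take $w\in\bar\sigma$ and $\xi\in O_\sigma$. If $(1-t)\xi-tw\in N_\sigma$ for some $t\in[0,1]$, then $(1-t)\xi\in N_\sigma$. This forces $t=1$ and $-w\in N_\sigma$, which is impossible. So $O_\sigma$ is star-shaped about each point of $-\bar\sigma$, and in particular it is acyclic. Moreover, $O_\sigma$ is $G$-invariant, $O_{g\sigma}=O_\sigma$, and $O_\tau\subset O_\sigma$ for $\tau\subset\sigma$.

Suppose that $\theta$ exists, and consider the equivariant map
\[
\pi:Z=B\times E_1\to V,\qquad \pi(w,z)=-w.
\]
Assign the acyclic complex $C(O_\sigma)$ to each $\sigma\subset\partial Z$, and $C(V)$ to every other simplex. Both $\theta$ and $\pi_\#$ respect this assignment, so they are joined by an equivariant chain homotopy that respects it too. They therefore induce the same map
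\[
H^N_G(V,V\setminus\{0\};\F)\to H^N_G(Z,\partial Z;\F),\qquad N=\dim V.
\]
Here $H^*_G$ is Borel cohomology. It is computed as $\mathrm{Ext}^*_{\F G}(\,\cdot\,,\F)$ of the relative chain complex, so it depends only on equivariant chain homotopy classes. The map induced by $\theta$ is zero, since $\theta$ takes values in $C(V\setminus\{0\})$.

On the other hand, $V$ is orientable modulo $p$, and its Thom class is the product of the Thom classes of $V_0$ and $V_1$. The pullback of this class by $\pi$ is the product of a generator of $H^{\dim V_0}(B,\partial B;\F)$ and the Euler class of $V_1$ in $H^{\dim V_1}(E_1/G;\F)$. It remains to see that this Euler class is nonzero, which is the standard fact behind \cite{oz,vol}.

The representation $V_1$ is a sum of nontrivial irreducible representations, of dimension one if $p=2$ and of dimension two otherwise. Their Euler classes are nonzero linear forms in a polynomial subalgebra of $H^*(G;\F)$, so their product is nonzero. Since $E_1$ is $(\dim V_1-1)$-connected, the map $H^{\dim V_1}(G;\F)\to H^{\dim V_1}(E_1/G;\F)$ is injective. So $\pi$ induces a nonzero map, a contradiction.\qed

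\section{Proof of Proposition~\ref{avoid}}\label{poly}

Write $E=G^{*n}$. We will colour a large fixed set of interpolation nodes with the elements of $G$, in a way that varies slowly with a point $z\in E$. Replacing $z$ by $gz$ changes the colours, but not the set of tuples of nodes that have to be avoided. The polynomials attached to these tuples can therefore be chosen to depend only on the orbit of $z$.

By (\ref{sparse}) there is a $\be\in(0,1)$ such that
\begin{equation}\label{beta}
\sum_{\chi\in\Sb}\frac{|\chi|^{|\chi|}}{|\chi|!\,(\be q)^{|\chi|}}<1.
\end{equation}
Fix an integer $L>3n/(1-\be)$ and a set $\Gamma\subset\F$ of $qL$ elements, called {\sl nodes}. Label the nodes by the pairs $(i,g)\in[L]\times G$.

\medskip
{\bf Step 1: colouring the nodes.} For a point $z=\sum_x\lambda_x\,(x,g_x)$ of $E$ put $\Lambda_x(z)=\lambda_1+\ldots+\lambda_x$. Given $i\in[L]$, let $x$ be the least index with $\Lambda_x(z)\ge i/L$. Then $\lambda_x>0$, so $g_x$ is defined, and we set
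\[
\kappa_z(i,g)=g_x\,g .
\]
The colouring $\kappa_z:\Gamma\to G$ takes each value exactly $L$ times, and $\kappa_{gz}=g\kappa_z$. Let $U_z$ be the set of nodes $(i,g)$ such that $|\Lambda_x(z)-i/L|\le 1/L$ for some $x$. Then $|U_z|\le 3nq$ and $U_{gz}=U_z$.

Let $\T$ be an iterated barycentric subdivision of $E$ on whose simplices each $\Lambda_x$ varies by less than $1/L$. Then
\begin{equation}\label{slow}
\kappa_{z'}=\kappa_z\ \mbox{ outside } U_z,\quad\mbox{whenever $z,z'$ lie in a common simplex of }\T.
\end{equation}
Indeed, for $(i,g)\notin U_z$ the points $z$ and $z'$ select the same index $x$. They also have the same $g_x$, since they lie in a common face of $E$.

\medskip
{\bf Step 2: a polynomial for each vertex.} We work in $\F[t_1,\ldots,t_n]$. For $J\subset[n]$ and $b:J\to\Gamma$, let $I_b$ be the ideal generated by the polynomials $t_x-b(x)$, $x\in J$. Call $b$ {\sl bad} for a vertex $v$ of $\T$ if $\kappa_v\circ b\in\Sb$. Each $\chi\in\Sb$ accounts for $L^{|\chi|}$ bad maps.

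Let $m$ be a large integer and put $\nu=\lfloor\be qLm\rfloor+1$. The polynomials of degree less than $\nu$ in each variable form a space of dimension $\nu^n$. If $|J|=j$, then membership in $I_b^{\,jm}$ imposes at most $\binom{jm+j-1}{j}\nu^{n-j}$ linear conditions on this space. Sum these numbers over all $b$ that are bad for $v$, and divide by $\nu^n$. As $m\to\infty$ the result tends to the left hand side of (\ref{beta}). So we can fix $m$ such that, for every $v$, there is a nonzero $P_v$ in this space with
\[
P_v\in I_b^{\,|J|m}\quad\mbox{ for every $b:J\to\Gamma$ that is bad for }v.
\]
Since $\Sb$ is invariant, $v$ and $gv$ have the same bad maps, and we choose $P_{gv}=P_v$. Define
\[
f_v=P_v\prod_{x\in[n]}\ \prod_{\ga\in U_v}(t_x-\ga)^m .
\]
Then $f_{gv}=f_v$. The degree of $f_v$ in each variable is at most $D=\nu-1+3nqm$, and $D<qLm$ by the choice of $L$. As $\F$ is infinite, there is a point $y\in\F^n$ with $f_v(y)\ne 0$ for all $v$.

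\medskip
{\bf Step 3: a polynomial for each simplex.} Choose an integer $K>2n$ so large that
\[
KD<hqL,\qquad\mbox{where } h=(K-2n)m.
\]
Let $\mu_v(z)$ denote the barycentric coordinates of $z\in E$ with respect to $\T$. Let $\T'$ be an iterated barycentric subdivision of $\T$ on whose simplices each $\mu_v$ varies by at most $1/K$. For a closed simplex $\sigma$ of $\T'$ define
\[
k_v(\sigma)=\min_{z\in\sigma}\lfloor K\mu_v(z)\rfloor,\qquad k(\sigma)=\sum_v k_v(\sigma),\qquad F_\sigma=\prod_v f_v^{\,k_v(\sigma)}.
\]
For each $z\in\sigma$ we have $K\mu_v(z)-2\le k_v(\sigma)\le K\mu_v(z)$, and at most $n$ of the $\mu_v(z)$ are nonzero. Hence
\[
K-2n\le k(\sigma)\le K.
\]
Note that $F_{g\sigma}=F_\sigma$ and $F_\sigma(y)\ne 0$, and that $k_v(\tau)\ge k_v(\sigma)$ whenever $\tau\subset\sigma$. Write $\kappa_\sigma$ for the colouring at the barycentre of $\sigma$, so that $\kappa_{g\sigma}=g\kappa_\sigma$.

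Call $v$ {\sl active} for $\sigma$ if $k_v(\sigma)>0$. An active vertex belongs to every simplex of $\T$ that meets $\sigma$. Call a node {\sl dead} for $\sigma$ if it lies in $U_v$ for every active $v$. We need three facts.

\begin{itemize}
\item[(a)] If $\ga$ is dead for $\sigma$, then $(t_x-\ga)^h$ divides $F_\sigma$ for every $x$.
\item[(b)] If $\ga$ is not dead for $\sigma$, then $\kappa_\sigma(\ga)=\kappa_{\sigma'}(\ga)=\kappa_v(\ga)$ for every simplex $\sigma'\supset\sigma$ of $\T'$ and every $v$ that is active for $\sigma$.
\item[(c)] If $b:J\to\Gamma$ takes no value that is dead for $\sigma$, and $\kappa_\sigma\circ b\in\Sb$, then $F_\sigma$ lies in the ideal generated by the polynomials $(t_x-b(x))^h$, $x\in J$.
\end{itemize}

Fact (a) holds because $m\,k(\sigma)\ge h$. For (b), choose an active $v_0$ with $\ga\notin U_{v_0}$ and apply (\ref{slow}) with $z=v_0$. For (c), fact (b) shows that $b$ is bad for every active vertex. Hence
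\[
F_\sigma\in I_b^{\,|J|\,m\,k(\sigma)}\subset I_b^{\,|J|\,h}.
\]
A monomial of degree $|J|h$ in $|J|$ variables has an exponent that is at least $h$, and (c) follows.

\medskip
{\bf Step 4: acyclic carriers.} For $J\subset[n]$ and $c\ge 1$, let $R_J(c)$ be the space of polynomials in the variables $t_x$, $x\in J$, of degree less than $c$ in each. In particular $R_\emptyset(c)=\F$. For $I\subset[n]$ define a chain complex
\[
\A_I(c)=\bigoplus_{J\subset I}R_J(c),
\]
with $R_J(c)$ in degree $|J|-1$. For $J=\{x_0<\ldots<x_j\}$ and $P\in R_J(c)$, the boundary is
\[
\partial P=\sum_{i=0}^j(-1)^i\,P|_{t_{x_i}=y_{x_i}},
\]
where the $i$th term belongs to the summand indexed by $J\setminus\{x_i\}$. Up to a shift of degrees, $\A_I(c)$ is the tensor product over $x\in I$ of the two-term complexes $R_{\{x\}}(c)\to\F$ given by evaluation at $y_x$. These maps are onto. By the K\"unneth formula, $\A_I(c)$ has no homology in degrees up to $|I|-2$.

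Put $\A=\A_{[n]}(hqL)$, with the trivial action of $G$. For $\sigma\in\T'$ let $I(\sigma)$ be the domain of the smallest face of $E$ containing $\sigma$. Let $F_\sigma^J$ be obtained from $F_\sigma$ by substituting $t_x=y_x$ for all $x\notin J$. Define
\[
\D(\sigma)=\bigoplus_{J\subset I(\sigma)}F_\sigma^J\cdot R_J\bigl(hqL-k(\sigma)D\bigr)\subset\A.
\]
Here $hqL-k(\sigma)D\ge 1$ by the choice of $K$, and each $F_\sigma^J$ is nonzero since $F_\sigma(y)\ne 0$. So $\D(\sigma)$ is a subcomplex containing $\A_{-1}=\F$, and multiplication by the $F_\sigma^J$ is an isomorphism onto it from $\A_{I(\sigma)}(hqL-k(\sigma)D)$. As $\dim\sigma\le|I(\sigma)|-1$, we get $H_{\dim\sigma-1}(\D(\sigma))=0$.

If $\tau\subset\sigma$, then $I(\tau)\subset I(\sigma)$, and $F_\tau/F_\sigma$ is a polynomial of degree at most $(k(\tau)-k(\sigma))D$ in each variable. Thus $\D(\tau)\subset\D(\sigma)$. Clearly $\D(g\sigma)=\D(\sigma)$. The carrier lemma now gives a chain map
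\[
\Phi:C(\T')\to\A\quad\mbox{ with }\quad\Phi(\sigma)\in\D(\sigma)\quad\mbox{ and }\quad\Phi(g\sigma)=\Phi(\sigma).
\]

\medskip
{\bf Step 5: Hermite interpolation.} A polynomial in one variable of degree less than $hqL$ is determined by its residues modulo $(t-\ga)^h$, $\ga\in\Gamma$. So for each $x$ there are linear functionals $\ell_{x,\ga}$ on $\F[t]$, with $\ell_{x,\ga}$ vanishing on the multiples of $(t-\ga)^h$, such that
\begin{equation}\label{hermite}
P(y_x)=\sum_{\ga\in\Gamma}\ell_{x,\ga}(P)\quad\mbox{ whenever }\deg P<hqL.
\end{equation}
For $b:J\to\Gamma$ let $\ell_b=\bigotimes_{x\in J}\ell_{x,b(x)}$. This is a functional on polynomials in the variables $t_x$, $x\in J$. It vanishes on the ideal generated by the $(t_x-b(x))^h$.

Given a colouring $\kappa:\Gamma\to G$, define $\rho_\kappa:\A\to C(E)$ by
\[
\rho_\kappa(P)=\sum_{b:J\to\Gamma}\ell_b(P)\,[\kappa\circ b]\qquad\mbox{for } P\in R_J(hqL),
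\]
where $[\kappa\circ b]$ is the face $\kappa\circ b$ of $E$, oriented by increasing $x$. By (\ref{hermite}), $\rho_\kappa$ is a chain map. Also $\rho_{g\kappa}=g\rho_\kappa$.

Let $P$ lie in the summand of $\D(\sigma)$ indexed by $J$, and suppose that $\ell_b(P)\ne 0$ for some $b:J\to\Gamma$. Then $P$ is a multiple of $F_\sigma^J$, and substituting values for the variables outside $J$ does not affect the conclusions of (a) and (c). By (a), no value of $b$ is dead for $\sigma$. By (c), applied to the restrictions of $b$, the face $\kappa_\sigma\circ b$ contains no member of $\Sb$. Together with (b) this proves two statements.

\begin{itemize}
\item[(d)] If $\tau\subset\sigma$, then $\rho_{\kappa_\tau}=\rho_{\kappa_\sigma}$ on $\D(\tau)$.
\item[(e)] Every chain in $\rho_{\kappa_\sigma}(\D(\sigma))$ is a combination of faces that contain no member of $\Sb$.
\end{itemize}

Define $\phi'(\sigma)=\rho_{\kappa_\sigma}\Phi(\sigma)$ for the simplices $\sigma$ of $\T'$. If $\partial\sigma=\sum\pm\tau$, then by (d)
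\[
\partial\phi'(\sigma)=\sum\pm\rho_{\kappa_\sigma}\Phi(\tau)=\sum\pm\rho_{\kappa_\tau}\Phi(\tau)=\phi'(\partial\sigma).
\]
So $\phi'$ is a chain map. It is equivariant, because $\phi'(g\sigma)=\rho_{g\kappa_\sigma}\Phi(\sigma)=g\phi'(\sigma)$.

Let $\phi$ be the subdivision map $C(E)\to C(\T')$ followed by $\phi'$. A face $\al$ with domain $J$ is subdivided into simplices $\sigma$ with $I(\sigma)=J$ and $\dim\sigma=|J|-1$. For each of these, $\Phi(\sigma)$ lies in the summand indexed by $J$. Hence $\phi(\al)$ is a combination of faces with domain $J$, and by (e) none of them contains a member of $\Sb$.\qed

\end{document}
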